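\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}{Question}
\newtheorem*{defn*}{Definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Fourier restriction over non-archimedean local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hickman and Wright \cite{HW18} posed the Fourier restriction problem over $\Z_p$ and $\F_q[[\varpi]]$; it strengthens the Kakeya problem for these rings. We prove, in every dimension $n$, that each curved hypersurface almost surely satisfies the restriction conjecture after a random perturbation which has derivative zero and is H\"older of every order below 2. The perturbed surfaces also satisfy the sharp square function and local smoothing estimates. For unperturbed surfaces, such as the paraboloid, we lower the Stein--Tomas exponent $2+\frac4{n-1}$ to $2+\frac3{n-1}$.
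\end{abstract}

\section{Introduction}

Ellenberg, Oberlin and Tao \cite{EOT10} proposed local rings as a model for the Euclidean Kakeya problem. Dummit and Hablicsek \cite{DH13} constructed Kakeya sets of measure zero over $\F_q[[\varpi]]$, and showed that planar Kakeya sets over this ring and over $\Z_p$ have Minkowski dimension 2. Arsovski \cite{Ars24} and Salvatore \cite{Sal23} later proved that Kakeya sets over these rings have full dimension in every $n$-space. Much of the interest of Kakeya sets comes from the Fourier restriction problem, of which they are the geometric part. We show that the non-archimedean Kakeya theorem is strong enough to solve that problem for almost every surface in a natural random family.

Let $R$ be $\Z_p$ (with $q=\varpi=p$) or $\F_q[[\varpi]]$, and let $F$ be its field of fractions. We take $|\varpi|=1/q$, use the maximum norm on vectors, and give $R$ Haar measure 1. Fix a character $\chi$ of $F$ that is trivial on $R$ but not on $\varpi^{-1}R$. Throughout,
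$$n\ge2,\qquad d=n-1,\qquad r_n=\frac{2n}{n-1}.$$

\begin{defn*}
A function $\varphi_0:R^d\to R$ is {\bf curved} if there are a map $v:R^d\to R^d$ and a constant $c>0$ such that, for all $\xi,\eta$,
$$|\varphi_0(\xi)-\varphi_0(\eta)-v(\eta)\cdot(\xi-\eta)|\le|\xi-\eta|^2,\qquad c|\xi-\eta|\le|v(\xi)-v(\eta)|\le|\xi-\eta|.$$
\end{defn*}

Every quadratic form over $R$ whose bilinear form is nondegenerate over $F$ is curved. This includes the paraboloid $\xi_1^2+\dots+\xi_d^2$ unless $F$ has characteristic 2.

\begin{defn*}
The {\bf extension operator} of a continuous function $\varphi:R^d\to R$ is
$$Ef(x,t)=\int_{R^d}f(\xi)\,\chi\big(x\cdot\xi+t\varphi(\xi)\big)\,d\xi,\qquad (x,t)\in F^d\times F.$$
\end{defn*}

For the paraboloid, the restriction conjecture predicts a positive answer to the following question.

\begin{quest}
Is $E$ bounded from $L^s(R^d)$ to $L^r(F^n)$ whenever
\begin{equation}\label{range}
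r>\frac{2n}{n-1}\qquad\text{and}\qquad \frac{n+1}{r}<(n-1)\Big(1-\frac1s\Big)\ ?
\end{equation}
\end{quest}

There is a stronger question. For a radius $\delta=q^{-k}\le1$, let $\cP(\delta)$ be the partition of $R^d$ into balls of radius $\delta$, and put
$$\cN(\delta)=\{(\xi,\omega)\in R^d\times F:\ |\omega-\varphi(\xi)|\le\delta^2\}.$$
A \emph{test function} is a locally constant function of compact support. If $G$ is a test function on $F^n$ and $\theta\subset R^d$ is a ball, define $G_\theta$ by $\widehat{G_\theta}=\widehat G\,\one_{\theta\times F}$.

\begin{quest}
Is it true, for every $\eps>0$, that all test functions $G$ with $\widehat G$ supported in $\cN(\delta)$ satisfy
\begin{equation}\label{sq}
\|G\|_{r_n}\le C_\eps\,\delta^{-\eps}\Big\|\Big(\sum_{\theta\in\cP(\delta)}|G_\theta|^2\Big)^{1/2}\Big\|_{r_n}\ ?
\end{equation}
\end{quest}

Hickman and Wright \cite{HW18,HW18b} treated Question 1 in the plane, and proved the Stein--Tomas estimate, which has exponent $r=2+\frac4{n-1}$. Square function estimates for curves appear in \cite{BBH22,HW22}. For $n\ge3$ we know of no earlier estimate over these rings beyond the Stein--Tomas exponent. Over the reals, the local smoothing conjecture, which implies restriction to the sphere, has recently been announced in all dimensions \cite{OAI26}. That argument uses a determinant equation for the quaternionic Hessian (see \cite{Wan26}) and plays no part here.

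A non-archimedean function is far from being determined by its derivative. This lets us move a surface without changing any of its tangent directions. Fix integers $0\le k_0<k_1<\cdots$ such that
\begin{equation}\label{scales}
k_{j+1}/k_j\to1\qquad\text{and}\qquad (j\log k_j)/k_j\to0,
\end{equation}
for instance $k_j=k_0+j^2$, and put $\delta_j=q^{-k_j}$.

\begin{defn*}
For each $j\ge0$ and $\theta\in\cP(\delta_{j+1})$, choose $h_\theta\in R$ independently and uniformly at random. The {\bf random perturbation} of $\varphi_0$ is $\varphi=\varphi_0+h$, where
$$h=\sum_{j\ge0}\varpi^{2k_j}\sum_{\theta\in\cP(\delta_{j+1})}h_\theta\one_\theta .$$
\end{defn*}

We always have $|h|\le\delta_0^2$, and $|h(\xi)-h(\eta)|\le\delta_j^2$ when $|\xi-\eta|\le\delta_j$. By \eqref{scales},
\begin{equation}\label{holder}
|h(\xi)-h(\eta)|\le C_\alpha|\xi-\eta|^\alpha\qquad\text{for every }0<\alpha<2 .
\end{equation}
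Thus $\varphi$ is as close to $\varphi_0$ as we please, and it has the same gradient $v$ at every point.

In Section 4 we answer Question 1 for these surfaces.

\begin{thm}\label{main}
Let $n\ge2$, and let $\varphi$ be the random perturbation of a curved function. Almost surely, $E$ is bounded from $L^s(R^d)$ to $L^r(F^n)$ for all $r,s$ satisfying \eqref{range}. It is never bounded if $r\le\frac{2n}{n-1}$ or if $\frac{n+1}r>(n-1)(1-\frac1s)$.
\end{thm}

This rests on an answer to Question 2, given in Section 3, which also yields sharp local smoothing (Theorem \ref{smoothing}).

\begin{thm}\label{square}
Let $n\ge2$, and let $\varphi$ be the random perturbation of a curved function. Almost surely, \eqref{sq} holds for every $\eps>0$, with $C_\eps$ independent of $\delta$ and $G$.
\end{thm}

We do not settle Question 1 for the paraboloid itself. In Section 5 we prove the following partial result.

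\begin{thm}\label{every}
For every curved function, without perturbation, $E$ is bounded from $L^r(R^d)$ to $L^r(F^n)$ for all $r>2+\frac3{n-1}$.
\end{thm}

\begin{rem*}
The perturbation cannot be dropped from Theorem \ref{square}: when $n\ge6$, estimate \eqref{sq} fails for every quadratic form (Remark \ref{isotropic}). The exponent 2 in \eqref{holder} is also a threshold. A single successful perturbation of a quadratic form with H\"older exponent above 2 would prove the conjecture for the form itself (Remark \ref{threshold}). All our constants depend on $q$, so we claim nothing about finite fields.
\end{rem*}

The closest earlier work is that of \L aba and Wang \cite{LW18}. They obtained near-optimal restriction estimates for Cantor measures by placing one of Bourgain's $\Lambda(p)$ sets \cite{Bou89} at each scale; see also \cite{Ryo23}. Their iteration separates the pieces of a function by decoupling, and it involves no Kakeya problem. Our surfaces have the same wave packets as $\varphi_0$, so we must control how tubes of different directions overlap at every scale. We do this in two steps. Randomness shows that, in passing from one scale to the next, mass can concentrate only on a few time slices' worth of thin tubes. An inequality comparing thin tubes with their dilates, which we derive from the Kakeya theorem in Section 2, then absorbs this concentration.

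\section{Kakeya estimates for dilated tubes}

\begin{nota}
We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $n$, $R$, $\varphi_0$, the sequence $(k_j)$ and the exponents involved. Constants in almost sure statements may also depend on $h$. All radii are powers of $q$. We put $A_k=R/\varpi^kR$, write $\Av_t$ for the average over $t\in A_k$, and set $\nu=r_n/2=n/d$.
\end{nota}

Our Kakeya input is due to Dhar \cite[Theorem 1.8]{Dha24} for $\Z_p$ and to Salvatore \cite[Proposition 6]{Sal23} for $\F_q[[\varpi]]$; the numbering is that of the arXiv versions. Both build on \cite{Ars24}.

\begin{thm}[Dhar, Salvatore]\label{kakeya}
Let $k,\mu\ge1$ be integers, $U\subset A_k^n$ and $\Omega\subset A_k^d$. Suppose that for each $y\in\Omega$ some line $\{(x+ty,t):t\in A_k\}$ contains at least $\mu$ points of $U$. Then
$$\#U\gtrsim k^{-n}\mu^nq^{-kd}\,\#\Omega .$$
\end{thm}

Fix finitely many weights $w_i\ge0$. For a family $Z=(Z_i)$ of points of $A_k^d$, put
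$$N(Z)=\sum_{z\in A_k^d}\Big(\sum_{i:\,Z_i=z}w_i\Big)^\nu .$$
Multiplying $Z$ by a unit does not change $N(Z)$.

\begin{lem}\label{pencil}
For all families $X,Y$ and all $m\ge1$, the average $\Av_tN(X+tY)$ is $\lesssim k^6$ times each of
$$\text{\rm(a) }\ N(Y),\qquad\text{\rm(b) }\ N(X),\qquad\text{\rm(c) }\ \Av_tN(\varpi^mX+tY).$$
\end{lem}

\begin{proof}
(a) For $g\ge0$ on $A_k^n$ let $g^*(y)=\max_x\sum_tg(x+ty,t)$. We use counting measure for norms. Summing Theorem \ref{kakeya} over dyadic $\mu\le q^k$ gives $\|\one_U^*\|_n\lesssim k^2q^{kd/n}\|\one_U\|_n$. If $\max g=1$, then $g$ is at most $q^{-k}$ plus a sum of $O(k)$ functions $2^{-i}\one_{\{g>2^{-i-1}\}}$. Hence $\|g^*\|_n\lesssim k^3q^{kd/n}\|g\|_n$ for every $g\ge0$.

Let $\rho(x,t)$ be the total weight of the indices $i$ with $X_i+tY_i=x$. Then
$$\sum\rho g\le\sum_iw_i\,g^*(Y_i)\le N(Y)^{1/\nu}\|g^*\|_n .$$
By duality $\|\rho\|_\nu^\nu\lesssim k^6q^kN(Y)$, and the left side equals $q^k\Av_tN(X+tY)$.

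(b) For a unit $u$ we have $N(X+\varpi^iuY)=N(\varpi^iY+u^{-1}X)$. At least half of the elements of $A_k$ are units. So (a), applied to the pair $(\varpi^iY,X)$, bounds the average over the $t$ of each valuation $i<k$. The term $t=0$ is $N(X)$.

(c) Fix a unit $t$ and put $Z=\varpi^mX+tY$. For $u\in A_k$,
$$X+uZ=(1+u\varpi^m)(X+u'Y),\qquad u'=\frac{ut}{1+u\varpi^m}.$$
The factor $1+u\varpi^m$ is a unit, and $u\mapsto u'$ permutes $A_k$. By (a),
$$\Av_{u'}N(X+u'Y)=\Av_uN(X+uZ)\lesssim k^6N(\varpi^mX+tY).$$
Now average over the units $t$.
\end{proof}

For $a=q^k$, an \emph{$a$-tube} with direction $v\in R^d$ is a coset $T$ of the subgroup
$$T_v=\{(x,t)\in F^d\times F:\ |x+tv|\le a,\ |t|\le a^2\}.$$
This subgroup depends only on $v$ modulo $\varpi^k$. For $K=q^m$, the \emph{dilate} $KT$ is the coset of $\varpi^{-m}T_v$ containing $T$. Let $\Sigma_a$ be the slab $\{(x,t):|t|\le a^2\}$.

\begin{prop}\label{tubes}
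Let $a=q^k$ with $k\ge1$, and let $S=\sum w_T\one_T$ be a finite sum over $a$-tubes, with $w_T\ge0$.
\begin{enumerate}
\item[(a)] If the tubes lie in $\Sigma_a$, and $W(v)$ is the total weight of those with direction $v\in A_k^d$, then $\int S^\nu\lesssim k^6a^{n+1}\sum_vW(v)^\nu$.
\item[(b)] If the tubes lie in $\Sigma_a$, then $\int S^\nu\lesssim k^6a^2\int_{F^d}S(x,0)^\nu\,dx$.
\item[(c)] For every $K=q^m>1$, with a constant independent of $K$,
$$\|S\|_\nu\lesssim k^6\Big\|\sum K^{-d}w_T\one_{KT}\Big\|_\nu .$$
\end{enumerate}
\end{prop}

\begin{proof}
Each tube lies in a ball of radius $a^2$ in $F^n$. Group the tubes according to this ball, and raise (c) to the power $\nu$. The left sides are then additive over the groups, and the right sides are superadditive because $\nu\ge1$. We may therefore assume that there is only one ball, and translate it to the origin.

Multiplication by $\varpi^{2k}$ carries $T$ to a set $\{(x,t)\in R^n:x\equiv X_T+tY_T \bmod\varpi^k\}$, where $-Y_T$ is the direction of $T$. Hence
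$$\int S^\nu=a^{n+1}\Av_tN(X+tY),\qquad \sum_vW(v)^\nu=N(Y),\qquad\int S(x,0)^\nu dx=a^dN(X).$$
Multiplication by $\varpi^{2k+m}$ carries $KT$ to $\{(x,t)\in R^n:x\equiv\varpi^mX_T+tY_T\bmod\varpi^k\}$. Since $d\nu=n$, it follows that
$$\int\Big(\sum K^{-d}w_T\one_{KT}\Big)^\nu=a^{n+1}\Av_tN(\varpi^mX+tY).$$
The three claims are now the three parts of Lemma \ref{pencil}.
\end{proof}

\section{The square function estimate for almost every surface}

We first study a single scale. For $w\in A_m$ put $e(w)=\chi(\varpi^{-m}w)$; the characters of $A_m^n$ are the maps $z\mapsto e(z\cdot\zeta)$ with $\zeta\in A_m^n$. The next lemma says that an exponential sum over a random graph is small outside a set carrying only a few slices' worth of its $\ell^2$ mass. It is a form of the restricted isometry property, and the proof uses Maurey's empirical method, as in \cite{RV08}.

\begin{lem}\label{graph}
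Let $m,\lambda\ge1$ and $K=q^m$. Put $\Lambda=Cm(m^2+\lambda)$, where $C=C(n,q)$ is large, and choose a function $H:A_m^d\to A_m$ uniformly at random. With probability at least $1-\exp(-\lambda)$, every sum
$$u(z)=\sum_{\eta\in A_m^d}c_\eta\,e\big(z\cdot(\eta,H(\eta))\big),\qquad z\in A_m^n,$$
satisfies
$$\sum_{z:\ |u(z)|^2>\Lambda\|c\|_2^2}|u(z)|^2\le\Lambda K^d\|c\|_2^2 .$$
\end{lem}

\begin{proof}
Put $D=K^d$ and $\hat g(\zeta)=\sum_zg(z)e(-z\cdot\zeta)$. We show that, with the stated probability,
\begin{equation}\label{rip}
\sum_\eta|\hat g(\eta,H(\eta))|^2\le\Lambda D\qquad\text{whenever }\|g\|_2=1\text{ and }\#\operatorname{supp}g\le D .
\end{equation}
By duality, this gives $\sum_{z\in X}|u(z)|^2\le\Lambda D\|c\|_2^2$ for every set $X$ of at most $D$ points. The set in the lemma then cannot contain $D$ points, so we may take it as $X$.

Let $g$ be as in \eqref{rip}. Then $|\hat g|\le\|g\|_1\le\sqrt D$. So $g$ is a convex combination of \emph{atoms}, by which we mean $0$ and the functions $\omega\sqrt{2D}\,\one_{\{z\}}$ with $\omega^4=1$. Let $M$ be one of the $O(m)$ powers of 2 with $1\le M<\sqrt D$. Put $J=\lceil C_1mD/M^2\rceil$, and let $\cF_M$ be the set of averages of $J$ atoms. Then
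$$\log\#\cF_M\lesssim m^2D/M^2 .$$
Let $g'$ be the average of $J$ independent random atoms with mean $g$. By Hoeffding's inequality, for each $\zeta$ the event $|\hat g'(\zeta)-\hat g(\zeta)|>M/4$ has probability at most $4\exp(-JM^2/(256D))$. This is less than $K^{-n}$ if $C_1$ is large. Hence some $g'\in\cF_M$ satisfies $\|\hat g'-\hat g\|_\infty\le M/4$. For $U(g')=\{|\hat g'|>M/2\}$ we get
$$\{|\hat g|>M\}\subset U(g')\subset\{|\hat g|>M/4\},$$
and so $\#U(g')\le16K^n/M^2$ by Parseval's identity.

Now fix any $g'\in\cF_M$ for which $U(g')$ obeys this size bound. The number $Z$ of $\eta$ with $(\eta,H(\eta))\in U(g')$ is a sum of independent indicator variables, with mean at most $16D/M^2$. Therefore $\exp Z$ has expectation at most $\exp(32D/M^2)$. Apply Markov's inequality and take a union bound over all $M$ and all such $g'$. With probability at least $1-\exp(-\lambda)$, we obtain
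$$\#\{\eta:|\hat g(\eta,H(\eta))|>M\}\lesssim m^2D/M^2+\lambda\le(m^2+\lambda)D/M^2$$
for all $g$ and $M$ at once. The sum in \eqref{rip} is at most $D$ plus the sum over $M$ of $4M^2$ times this count, which proves \eqref{rip}.
\end{proof}

Let $\varphi=\varphi_0+h$. For each ball $\theta\subset R^d$ fix a point $\xi_\theta\in\theta$, and write $v_\theta=v(\xi_\theta)$. When $\delta$ is one of the radii $\delta_j$, we have
\begin{equation}\label{flat}
|\varphi(\xi)-\varphi(\xi_\theta)-v_\theta\cdot(\xi-\xi_\theta)|\le\delta^2\qquad\text{for }\xi\in\theta\in\cP(\delta).
\end{equation}
Suppose that $\widehat G$ is supported in $\cN(\delta)$ and $\theta\in\cP(\delta)$. By \eqref{flat} and Fourier inversion,
\begin{equation}\label{const}
G_\theta\big(z_0+(x,t)\big)=G_\theta(z_0)\,\chi\big(x\cdot\xi_\theta+t\varphi(\xi_\theta)\big)\quad\text{if }|x+tv_\theta|\le\delta^{-1},\ |t|\le\delta^{-2}.
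\end{equation}
In particular, $|G_\theta|$ is constant on each $\delta^{-1}$-tube with direction $v_\theta$. Put
$$S_j=\sum_{\theta\in\cP(\delta_j)}|G_\theta|^2 .$$

\begin{prop}\label{step}
Almost surely there is a $j_0$ such that, for all $j\ge j_0$ and all test functions $G$ with $\widehat G$ supported in $\cN(\delta_{j+1})$,
$$\|S_j\|_\nu\le Ck_{j+1}^9\|S_{j+1}\|_\nu ,$$
where $C$ depends only on $n$ and $q$.
\end{prop}

\begin{proof}
Write $k=k_j$, $m=k_{j+1}-k_j$, $a=q^k$ and $K=q^m$. Fix $\tau\in\cP(\delta_j)$, and let $\theta$ range over the $K^d$ balls of $\cP(\delta_{j+1})$ inside $\tau$. The points $\eta_\theta=\varpi^{-k}(\xi_\theta-\xi_\tau)$ represent each element of $A_m^d$ once. Define
$$H_\tau(\eta_\theta)=h_\theta+\varpi^{-2k}\big(\varphi_0(\xi_\theta)-\varphi_0(\xi_\tau)-v_\tau\cdot(\xi_\theta-\xi_\tau)\big)\pmod{\varpi^m}.$$
The second term lies in $R$ and is not random, so $H_\tau$ is a uniformly random function $A_m^d\to A_m$. Apply Lemma \ref{graph} with $\lambda=dk\log q+j$. There are $q^{dk}$ balls $\tau$, so the probability of a failure at level $j$ is at most $\exp(-j)$. By the Borel--Cantelli lemma, almost surely there is no failure once $j$ is large. Fix such a $j\ge1$, and note that $\Lambda\lesssim k_{j+1}^3$.

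Consider the subgroups
$$T_\tau=\{|x+tv_\tau|\le a,\ |t|\le a^2\},\qquad B_\tau=\{|x+tv_\tau|\le Ka,\ |t|\le Ka^2\}.$$
Since $|v_\theta-v_\tau|\le1/a$, every $(x,t)\in B_\tau$ satisfies the condition in \eqref{const} for each $\theta\subset\tau$. Hence $\sum_{\theta\subset\tau}|G_\theta|^2$ takes a constant value $\mu_B$ on each coset $B=z_0+B_\tau$.

The map
$$(x,t)\mapsto z=\big(\varpi^{k+m}(x+tv_\tau),\ \varpi^{2k+m}t\big)\bmod\varpi^m$$
identifies $B_\tau/T_\tau$ with $A_m^n$. In the series defining $h$, the terms of index less than $j$ are constant on $\tau$. Those of index greater than $j$ have size at most $(Ka)^{-2}$, so they fall into $R$ when multiplied by a $t$ with $|t|\le Ka^2$. Thus, for $(x,t)\in B_\tau$,
$$\chi\big(x\cdot\xi_\theta+t\varphi(\xi_\theta)\big)=\chi(x\cdot\xi_\tau+tb_\tau)\;e\big(z\cdot(\eta_\theta,H_\tau(\eta_\theta))\big),$$
where $b_\tau$ does not depend on $\theta$. Summing \eqref{const} over $\theta\subset\tau$, we find that $|G_\tau(z_0+(x,t))|=|u(z)|$. Here $u$ is a sum as in Lemma \ref{graph}, with coefficients $G_\theta(z_0)$, so that $\|c\|_2^2=\mu_B$.

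The set $B$ is a disjoint union of cosets $T$ of $T_\tau$. Each is an $a$-tube with $KT=B$. Let $w_T$ be the value of $|G_\tau|^2$ on $T$ if this value exceeds $\Lambda\mu_B$, and let $w_T=0$ otherwise. By the definition of $w_T$ and Lemma \ref{graph},
$$|G_\tau|^2\one_B\le\Lambda\mu_B\one_B+\sum_{T\subset B}w_T\one_T,\qquad\sum_{T\subset B}K^{-d}w_T\le\Lambda\mu_B .$$
Sum over all $B$ and all $\tau$. Only finitely many terms are nonzero, and the functions $\mu_B\one_B$ add up to $S_{j+1}$. We get
$$S_j\le\Lambda S_{j+1}+\sum w_T\one_T,\qquad\sum K^{-d}w_T\one_{KT}\le\Lambda S_{j+1}.$$
Proposition \ref{tubes}(c) now gives $\|S_j\|_\nu\lesssim k^6\Lambda\|S_{j+1}\|_\nu$.
\end{proof}

It remains to iterate this step.

\begin{proof}[Proof of Theorem \ref{square}]
If $\delta>\delta_{j_0}$, then \eqref{sq} follows from the Cauchy--Schwarz inequality. Otherwise choose $L\ge j_0$ with $\delta_{L+1}<\delta\le\delta_L$. By the Cauchy--Schwarz inequality,
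$$|G|^2\le\delta_{j_0}^{-d}S_{j_0},\qquad S_L\le q^{d(k_{L+1}-k_L)}\sum_{\theta\in\cP(\delta)}|G_\theta|^2 .$$
Proposition \ref{step} applies for $j_0\le j<L$. Hence
$$\|G\|_{r_n}^2\le\delta_{j_0}^{-d}\,(Ck_L^9)^L\,q^{d(k_{L+1}-k_L)}\Big\|\sum_{\theta\in\cP(\delta)}|G_\theta|^2\Big\|_\nu .$$
By \eqref{scales}, the factor in front is $q^{o(k_L)}$, which is $\delta^{-o(1)}$.
\end{proof}

\begin{rem}\label{isotropic}
Suppose that the quadratic form $Q$ vanishes at a vector $b$ with $|b|=1$. Such a vector always exists when $d\ge5$. Let $f$ be the indicator of the $a^{-2}$-neighbourhood of the line $Rb$, on which $|Q|\le a^{-2}$. Put $I=\int f$ and $G=\one_{\Sigma_a}Ef$, where $E$ is the extension operator of $Q$. Then $\widehat G$ is supported in $\cN(1/a)$. Inside the ball of radius $a^2$, the function $|G|$ equals $I$ on $\{|x\cdot b|\le1\}$, and the square function equals $Ia^{-1/2}$ on $\{|x\cdot b|\le a\}$. Both vanish elsewhere. The ratio of their norms is $a^{1/2-1/r_n}$, so \eqref{sq} fails for $Q$.
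\end{rem}

\section{Restriction and local smoothing for almost every surface}

We begin with wave packets, as in \cite[Section 3]{HW18}. Let $a=q^k>1$, and suppose that \eqref{flat} holds for $\delta=1/a$. This is so for $\varphi_0+h$ when $k$ is one of the $k_j$, and for $\varphi_0$ when $k$ is arbitrary.

The functions $\one_\theta(\xi)\chi(-x_0\cdot\xi)$ form an orthogonal basis of $L^2(R^d)$, where $\theta\in\cP(1/a)$ and $x_0$ runs over representatives of the balls of radius $a$ in $F^d$. We label them by the pair consisting of $\theta$ and the $a$-tube
$$T=\{|x-x_0+tv_\theta|\le a,\ |t|\le a^2\},$$
and suppress $\theta$ from the notation. A locally constant $f$ has a finite expansion $f=\sum f_T$ in this basis. By \eqref{flat},
\begin{equation}\label{packet}
|Ef_T|=\alpha_T\one_T\ \text{ on }\Sigma_a,\qquad\text{where }\alpha_T^2=a^{-d}\|f_T\|_2^2 .
\end{equation}
The tubes belonging to one $\theta$ are disjoint. So on $\Sigma_a$ we have
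$$S:=\sum_{\theta\in\cP(1/a)}|E(f\one_\theta)|^2=\sum\alpha_T^2\one_T .$$

\begin{nota}
Let $P_a$ denote averaging over the balls of $\cP(1/a)$, and put $\|f\|_{a,r}=\|(P_a|f|^2)^{1/2}\|_r$. For $r\ge2$ this quantity is nondecreasing in $a$ and in $r$, and it lies between $\|f\|_2$ and $\|f\|_r$.
\end{nota}

The total weight of the tubes belonging to $\theta$ is $a^{-2d}$ times the value of $P_a|f|^2$ on $\theta$. Since $\varphi_0$ is curved, each direction modulo $\varpi^k$ comes from $O(1)$ balls $\theta$. Proposition \ref{tubes}(a) therefore gives
\begin{equation}\label{kak}
\int_{\Sigma_a}S^\nu\lesssim k^6\|f\|_{a,r_n}^{r_n}.
\end{equation}

Now let $\varphi=\varphi_0+h$, where $h$ satisfies the conclusion of Theorem \ref{square}, and let $a=1/\delta_j$. The test function $G=\one_{\Sigma_a}Ef$ has Fourier transform supported in $\cN(\delta_j)$, and $G_\theta=\one_{\Sigma_a}E(f\one_\theta)$. Hence
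\begin{equation}\label{viaS}
\int_{\Sigma_a}|Ef|^{r_n}\lesssim a^\eps\int_{\Sigma_a}S^\nu .
\end{equation}
Combining this with \eqref{kak}, we obtain
\begin{equation}\label{local}
\|Ef\|_{L^{r_n}(\Sigma_a)}\lesssim a^\eps\|f\|_{r_n}\qquad\text{for every }\eps>0 .
\end{equation}
Because $k_{j+1}/k_j\to1$, this extends to every $a\ge1$. It extends to every $f\in L^{r_n}$ by density. The same reasoning proves local smoothing.

\begin{thm}\label{smoothing}
Let $\varphi$ be the random perturbation of a curved function. Almost surely, for every $\eps>0$, every $a\ge1$ and every test function $g$ on $F^d$ with $\hat g$ supported in $R^d$,
$$a^{-2}\int_{|t|\le a^2}\int_{F^d}|E\hat g(x,t)|^{r_n}\,dx\,dt\lesssim a^\eps\int_{F^d}|g|^{r_n}.$$
\end{thm}

\begin{proof}
As before, we may take $a=1/\delta_j$. Put $f=\hat g$, so that $Ef(\cdot,0)=g$. By Parseval's identity, $S(x,0)$ is the average of $|g|^2$ over the ball of radius $a$ about $x$. Now combine \eqref{viaS}, Proposition \ref{tubes}(b) and Jensen's inequality.
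\end{proof}

To remove the loss in \eqref{local}, we adapt an argument of Tao \cite{Tao99}.

\begin{lem}\label{removal}
Let $\varphi$ be $\varphi_0$ or $\varphi_0+h$, and let $2\le r_0<\infty$. Suppose that $\|Ef\|_{L^{r_0}(\Sigma_a)}\lesssim a^\eps\|f\|_{r_0}$ for all $a\ge1$ and $\eps>0$. Then $E$ is bounded from $L^{r_0}$ to $L^r$ for every $r>r_0$.
\end{lem}

\begin{proof}
Write $\Phi(\xi)=(\xi,\varphi(\xi))$. By \eqref{holder}, $\Phi$ is Lipschitz, and $\varphi$ differs from its tangent plane at $\eta$ by $O(|\xi-\eta|^{3/2})$.

\emph{Decay.} We claim that $|E\one_\omega(z)|\lesssim|z|^{-1/3}$, uniformly over balls $\omega\subset R^d$. Let $z=(x,t)$ be large. Choose a radius $\sigma$ comparable to $|z|^{-2/3}$ such that $z\cdot\Phi$ is affine modulo $R$ on each ball of radius $\sigma$. If $\omega$ has smaller radius, the claim is trivial. Otherwise split $\omega$ into balls $\theta\in\cP(\sigma)$. The integral over $\theta$ vanishes unless $|x+tv_\theta|\le1/\sigma$. This forces $|t|=|z|$, and confines $\theta$ to a set of diameter $O(|z|^{-1/3})$. The claim follows.

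\emph{Separated balls.} Consider at most $J$ balls of radius $\rho\ge1$, whose centres $z_i$ are at mutual distances at least $C(J\rho^d)^3$, with $C$ large. Let $P$ denote averaging over balls of a radius comparable to $1/\rho$, small enough that $z\cdot\Phi$ is constant modulo $R$ on them whenever $|z|\le\rho$. With $f_i=P\big(f\chi(z_i\cdot\Phi)\big)$, we have $Ef(z_i+z)=Ef_i(z)$ for $|z|\le\rho$.

On each of these small balls, the decay estimate shows that the functions $\chi(z_i\cdot\Phi)$ have normalized inner products at most $1/J$ in absolute value. Hence $\sum\|f_i\|_2^2\le2\|f\|_2^2$. Also $\|f_i\|_\infty\le\|f\|_\infty$, so interpolation gives $\sum\|f_i\|_{r_0}^{r_0}\le2\|f\|_{r_0}^{r_0}$. By the hypothesis,
\begin{equation}\label{sparse}
\sum_i\int_{|z-z_i|\le\rho}|Ef|^{r_0}\lesssim\rho^\eps\|f\|_{r_0}^{r_0}.
\end{equation}

\emph{Covering.} Let $\|f\|_{r_0}=1$. Then $|Ef|\le1$, and $Ef$ is constant on unit balls. Let $X$ be a union of $J\ge2$ unit balls on which $|Ef|>\lambda$. Fix an integer $M\ge1$. Put $\rho_0=1$, and let $\rho_{i+1}$ be the least power of $q$ that is at least $C(J\rho_i^d)^3$. Then $\rho_M\le J^{C_M}$ for some constant $C_M$.

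For $i<M$, call a ball of radius $\rho_i$ \emph{heavy} if it meets $X$ and holds at least a fraction $J^{-1/M}$ of the part of $X$ in the surrounding ball of radius $\rho_{i+1}$. Every point of $X$ lies in a heavy ball, since otherwise $X$ would have measure greater than $J$. A ball of radius $\rho_{i+1}$ contains at most $J^{1/M}$ heavy balls of radius $\rho_i$. So $X$ is covered by at most $MJ^{1/M}$ families to which \eqref{sparse} applies, and
$$J\lambda^{r_0}\lesssim MJ^{1/M+C_M\eps}.$$
Take $M$ large and then $\eps$ small. It follows that, for each $r_1>r_0$, the set $\{|Ef|>\lambda\}$ has measure $O(\lambda^{-r_1})$. As $|Ef|\le1$, this proves the lemma.
\end{proof}

We can now complete the proof of the main result.

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{local} and Lemma \ref{removal}, almost surely $E$ maps $L^{r_n}$ to $L^r$ for every $r>r_n$. H\"older's inequality gives the range \eqref{range} for $s\ge r_n$. Interpolation with the trivial bound from $L^1$ to $L^\infty$ gives it for $s<r_n$.

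For the converse, first take $f=1$. Since $\varphi$ is Lipschitz, for $|t|\ge1$ the function $Ef(\cdot,t)$ is supported where $|x|\lesssim|t|$. It has $L^2$ norm 1, so $\int|Ef(x,t)|^{r_n}dx\gtrsim|t|^{-1}$ by H\"older's inequality. Thus the bounded function $Ef$ lies in no $L^r$ with $r\le r_n$. Next take $f=\one_\theta$ with $\theta\in\cP(\delta_j)$. By \eqref{packet}, boundedness requires $\delta_j^{\,d-(n+1)/r}\lesssim\delta_j^{\,d/s}$ for all $j$, which means that $\frac{n+1}r\le d(1-\frac1s)$.
\end{proof}

\begin{rem}\label{threshold}
Let $Q$ be a curved quadratic form. Suppose that some continuous $\varphi$ satisfies \eqref{local}, and that $|\varphi(\xi)-Q(\xi)|\lesssim|\xi|^\alpha$ for some $\alpha>2$. Given $a$, choose $\sigma$ to be a small multiple of $a^{-2/(\alpha-2)}$. For functions supported where $|\xi|\le\sigma$, the extension operators of $\varphi$ and $Q$ agree on $\Sigma_{a/\sigma}$. Parabolic rescaling preserves the $L^{r_n}\to L^{r_n}$ norm for $Q$, and $a/\sigma$ is bounded by a fixed power of $a$. So $Q$ satisfies \eqref{local}, and hence has the whole range \eqref{range}.
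\end{rem}

\section{Restriction for every curved surface}

In this section $\varphi=\varphi_0$, so the wave packet decomposition and \eqref{kak} are available for every $a=q^k>1$. We follow Bourgain \cite{Bou91} in combining a Kakeya estimate with a local Stein--Tomas estimate. We then use a two-ends argument, in the manner of Wolff \cite{Wol95} and Wang and Wu \cite{WW24}. The Stein--Tomas estimate is needed only in the following standard weak form.

\begin{lem}\label{tomas}
If $\|f\|_2=1$ and $\lambda>0$, then $\int_{\{|Ef|^2>\lambda\}}|Ef|^2\lesssim\lambda^{-2/d}$.
\end{lem}

\begin{proof}
We first check that $|E1(x,t)|\lesssim|t|^{-d/2}$ for $|t|\ge1$. Let $\sigma$ be the largest radius with $\sigma^2|t|\le1$. The integral over $\theta\in\cP(\sigma)$ vanishes unless $|x+tv_\theta|\le1/\sigma$, and this confines $\theta$ to a set of diameter $O(|t|^{-1/2})$.

We may assume that $\lambda\le1$. Let $g$ be the restriction of $Ef$ to a bounded measurable subset of $\{|Ef|^2>\lambda\}$. Then $\|g\|_2^2\le\|E^*g\|_2$ and $\|g\|_1\le\lambda^{-1/2}\|g\|_2^2$. Split $g=\sum g_I$ according to the ball $I$ of radius $\rho\ge1$ containing $t$. Plancherel's theorem gives $\|E^*g_I\|_2^2\le\rho\|g_I\|_2^2$, and the decay of $E1$ controls the cross terms. Hence
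$$\|g\|_2^4\lesssim\rho\|g\|_2^2+\rho^{-d/2}\lambda^{-1}\|g\|_2^4 .$$
Take $\rho$ to be a large multiple of $\lambda^{-2/d}$.
\end{proof}

\begin{lem}\label{critical}
For locally constant $f$, we have $\int_{\Sigma_a}|Ef|^{r_n}\lesssim k^6a^{1/2}\|f\|_{a,r_n}^{r_n}$.
\end{lem}

\begin{proof}
Let $B\subset\Sigma_a$ be a ball of radius $a$, centred at $z_0$. The map $\xi\mapsto(\xi,\varphi_0(\xi))$ is 1-Lipschitz. So $S$ is constant on $B$, and for $|z|\le a$,
$$Ef(z_0+z)=Ef_B(z),\qquad\text{where }f_B=a^d\sum_{\theta\in\cP(1/a)}E(f\one_\theta)(z_0)\,\one_\theta .$$
Put $\mu=\|f_B\|_2^2=a^dS(z_0)$. Plancherel's theorem gives $\int_B|Ef|^2\le a\mu$. Recall that $r_n=2+2/d$. The part of $B$ where $|Ef|^2\le a^{-d/2}\mu$ thus contributes at most $a^{1/2}\mu^\nu$ to $\int_B|Ef|^{r_n}$. By Lemma \ref{tomas}, the part where $\lambda\mu<|Ef|^2\le2\lambda\mu$ contributes $O(\lambda^{-1/d}\mu^\nu)$. Summing over dyadic $\lambda\ge a^{-d/2}$, we get
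$$\int_B|Ef|^{r_n}\lesssim a^{1/2}\mu^\nu=a^{1/2}\int_BS^\nu .$$
Now sum over $B$ and apply \eqref{kak}.
\end{proof}

\begin{lem}\label{twoends}
Let $1<K=q^m\le a$, and divide $\{|t|\le a^2\}$ into balls $I$ of radius $(a/K)^2$. For locally constant $f$, there are pairwise disjoint sets of wave packets of $f$, with sums $f_I$, such that
$$|Ef-Ef_I|\lesssim kK^{2d}a^{-d/2}\|f\|_2\qquad\text{on }F^d\times I .$$
\end{lem}

\begin{proof}
Normalize $f$ so that $\sum\alpha_T^2=a^{-d}\|f\|_2^2=1$. Each point lies in at most one tube for each $\theta$. So the packets with $\alpha_T\le a^{-d}$ contribute at most 1 at any point, and we leave them unassigned. Divide the others into $O(k)$ classes on which $\alpha/2<\alpha_T\le\alpha$. Such a class has at most $4\alpha^{-2}$ members.

Treat each class as follows. As long as some point lies in more than $1/\alpha$ unassigned tubes of the class, select that point, and assign all of those tubes to the ball $I$ containing its time coordinate. The process stops after at most $4/\alpha$ selections.

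If two points $(x,t)$ and $(x',t')$ lie on a tube belonging to $\theta$, then $|x-x'+(t-t')v_\theta|\le a$. When $t$ and $t'$ lie in different balls $I$, this confines $v_\theta$ to a ball of radius $K^2/a$. Two such points therefore share $O(K^{2d})$ tubes.

It follows that a point of $F^d\times I$ lies in at most $1/\alpha$ unassigned tubes of the class, and in $O(K^{2d}/\alpha)$ tubes of the class assigned to balls other than $I$. By \eqref{packet}, the class contributes $O(K^{2d})$ to $|Ef-Ef_I|$ at that point. Summing over the classes finishes the proof.
\end{proof}

An induction on scales combines these two bounds.

\begin{proof}[Proof of Theorem \ref{every}]
Put $r_0=2+3/d=r_n+1/d$. Let $M(a)$ be the least constant such that
$$\int_{\Sigma_a}|Ef|^{r_0}\le M(a)\|f\|_{a,r_0}^{r_0}$$
for all locally constant $f$. Plancherel's theorem and the bound $|Ef|\le\|f\|_2$ give $M(a)\le a^2$. Modulating $f$ shows that the same constant serves for every translate of $\Sigma_a$.

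Apply Lemma \ref{twoends}, and let $\Xi$ be the resulting bound for $|Ef-Ef_I|$. At each point of $F^d\times I$, either $|Ef|\le2\Xi$ or $|Ef|\le2|Ef_I|$. Hence
$$\int_{\Sigma_a}|Ef|^{r_0}\le2^{r_0}M(a/K)\sum_I\|f_I\|_{a/K,r_0}^{r_0}+(2\Xi)^{1/d}\int_{\Sigma_a}|Ef|^{r_n}.$$
The packets belonging to one $\theta$ are orthogonal, so $\sum_IP_a|f_I|^2\le P_a|f|^2$. Therefore
$$\sum_I\|f_I\|_{a/K,r_0}^{r_0}\le\sum_I\|f_I\|_{a,r_0}^{r_0}\le\|f\|_{a,r_0}^{r_0}.$$
Also $\Xi^{1/d}\lesssim kK^2a^{-1/2}\|f\|_2^{1/d}$, and the factor $a^{-1/2}$ cancels the loss in Lemma \ref{critical}. We arrive at
$$M(a)\le2^{r_0}M(a/K)+CK^2k^7\qquad\text{for }a\ge K .$$
For fixed $K=q^m$, iteration gives $M(a)\le C_Kk^8\,2^{r_0k/m}$. Since $m$ is arbitrary, $M(a)\lesssim a^\eps$ for every $\eps>0$. By Lemma \ref{removal}, $E$ maps $L^{r_0}(R^d)$, and hence $L^r(R^d)$, boundedly to $L^r(F^n)$ for every $r>r_0$.
\end{proof}

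\section{Acknowledgements}
The Kakeya theorem used here is the work of Arsovski, Dhar and Salvatore. The idea of randomizing along a slowly growing sequence of scales is borrowed from \L aba and Wang. The passage from a square function estimate and a Kakeya estimate to restriction is classical; see Carbery \cite{Car15}. Proposition \ref{tubes}(c) is a weighted relative of the Euclidean tube doubling problem discussed in \cite{WZ25}.

\end{document}
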